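\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\tilde O}
\newcommand{\hops}{\operatorname{hops}}
\newcommand{\offer}{\operatorname{offer}}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}

\title{All-Pairs Shortest Paths with Near-Optimal Time and Messages\\ in Distributed Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finding the distance between every two nodes is a basic task for a communication network, and its cost is measured both in rounds and in messages. In the CONGEST model each measure is understood on its own. Exact weighted all-pairs shortest paths (APSP) can be solved in $\Ot(n)$ rounds using up to $\Ot(n^3)$ messages [Bernstein--Nanongkai, STOC 2019], or with $\Ot(n^2)$ messages using $\Ot(n^2)$ rounds [Dufoulon et al., PODC 2025]. For unweighted graphs a tradeoff joins these two extremes. It has remained open whether some such tradeoff is unavoidable.

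We show that it is not. We give a randomized algorithm that solves exact APSP in $\Ot(n)$ rounds and with $\Ot(n^2)$ messages simultaneously, even when the weights are directed and may be negative. Both bounds are optimal up to polylogarithmic factors, and the message bound is optimal on every network topology. The algorithm builds on the pruned flooding that Das Sarma, Dinitz, and Pandurangan used to compute distance sketches. We turn it into a procedure for squaring a distance table whose traffic does not depend on the timing of messages, and then delegate that traffic to a few servers in each well-connected piece of the network. The same bounds follow for routing tables, diameter and minimum weight cycle, and they also hold in asynchronous networks.
\end{abstract}

\section{Introduction}

Shortest paths underlie much of what a communication network does, from filling its routing tables to locating its central nodes. In the distributed all-pairs shortest paths problem (APSP), each of the $n$ nodes starts out knowing only its own links and must learn its distance from every other node. Two resources are spent along the way. The number of rounds determines how long the network waits for the answer, and the number of messages determines how much bandwidth and energy the computation takes from other work. An algorithm that is optimal in both at once, up to polylogarithmic factors, is called \emph{singularly optimal}. Such algorithms are known for leader election~\cite{KPPRT15} and for minimum spanning trees~\cite{PRS17,Elk20}.

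For APSP the two goals appear to conflict. A fast algorithm keeps all of the $m$ edges busy. If each node tells its distances to its neighbors even once, then $\Theta(mn)$ messages have been sent, which is cubic in a dense network. A frugal algorithm lets one node collect a dense region and compute on behalf of its members. But that node may then have to deliver up to $n^2$ answers through its own edges, and this is slow.

The known bounds reflect this conflict. Bernstein and Nanongkai~\cite{BN19} solve exact weighted APSP in $\Ot(n)$ rounds, nearly matching an $\Omega(n)$ lower bound~\cite{ACKP21}, with $\Ot(mn)$ messages. (The notation $\Ot$ hides factors polylogarithmic in $n$.) Dufoulon, Pai, Pandurangan, Pemmaraju, and Robinson~\cite{DPPPR25} reduce the number of messages to a near-optimal $\Ot(n^2)$, in $\Ot(n^2)$ rounds. For unweighted graphs they also obtain $\Ot(n^{2-\epsilon})$ rounds and $\Ot(n^{2+\epsilon})$ messages for every $\epsilon\in[0,1]$. On dense networks, the round bound times the message bound is about $n^4$ in all of these results. This leaves open whether APSP has a singularly optimal algorithm, even without weights.

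We give such an algorithm for the general weighted problem. Our starting point is an idea that Das Sarma, Dinitz, and Pandurangan~\cite{DDP12} used for a different purpose, the distributed construction of Thorup--Zwick distance sketches~\cite{TZ05}. Their algorithm floods the network from larger and larger random sets of centers. A node relays an announcement only if it beats a threshold fixed by the earlier phases, and so it works for only a small \emph{bunch} of centers, however many are flooding.

\subsection{Our Contributions}

We work in the CONGEST model, which is described in Section~\ref{sec:model}. Briefly, time proceeds in rounds, and an edge can carry $O(\log n)$ bits in each direction per round. In Section~\ref{sec:main} we prove our main result.

\begin{theorem}\label{thm:intro_main}
There is a randomized distributed algorithm that, with high probability, takes $\Ot(n)$ rounds and $\Ot(n^2)$ messages, after which every node knows its exact distance from every other node. The weights may be directed, and may be zero or negative provided that no cycle is negative.
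\end{theorem}

Up to polylogarithmic factors, this improves the running time of the message-optimal algorithm of~\cite{DPPPR25} by a factor of $n$, and the message bound of~\cite{BN19} by a factor of $m/n$. It also improves on every point of the unweighted tradeoff.

The proof has two parts. The first uses pruned flooding to square a table of distance estimates, that is, to double the number of hops up to which the table is exact. We show that bunches stay small even though the table is inexact and obeys no triangle inequality. A node relays each center of its bunch once, with a value read from the table, so the order in which announcements arrive has no effect on what is sent.

The second part avoids sending an announcement to every neighbor. We split the edges into expanders, and in each of them a few high-degree nodes learn all the edges and act as \emph{servers}. The sources are divided among the servers in proportion to degree. A node reports to a server, and the server contacts only those neighbors that would accept the announcement. A server can be hit by a burst of reports and fall far behind. This would ruin a method that needs its steps to be taken in lockstep, such as breadth-first search, but by the first part it is harmless here.

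In Section~\ref{sec:ext} we use the same servers to recover the paths themselves and to solve related problems, and we drop the assumption of synchrony.

\begin{theorem}\label{thm:intro_ext}
With high probability, $\Ot(n)$ time and $\Ot(n^2)$ messages suffice to decide whether there is a negative cycle and, if there is none, to compute all distances, shortest-path routing tables, the diameter, the radius, and the minimum weight of a cycle. This holds in both synchronous and asynchronous networks.
\end{theorem}

Dufoulon et al.~\cite{DPPPR25} note that $\tilde\Omega(n^2)$ messages are necessary on a particular family of sparse graphs. A short counting argument in Section~\ref{sec:lower} shows that, once there are weights, no topology is easier.

\begin{theorem}\label{thm:intro_lower}
On every connected $n$-node network, solving weighted APSP with probability at least $2/3$ in polynomially many rounds requires $\Omega(n^2)$ messages, even if the topology is known to all nodes.
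\end{theorem}

\section{Related Work and Model}

\subsection{Related Work}

The round complexity of APSP has a long history. Without weights, $O(n)$ rounds suffice~\cite{HW12} and $\Omega(n/\log n)$ are needed~\cite{FHW12}. With weights, bounds of $\Ot(n^{5/3})$~\cite{Elk17} and $\Ot(n^{5/4})$~\cite{HNS17} preceded the near-linear bound of~\cite{BN19}. Ghaffari and Trygub~\cite{GT24} gave a second near-linear algorithm, for undirected graphs, which also sends $\Ot(mn)$ messages.

The closest result to ours is that of Dufoulon et al.~\cite{DPPPR25}. Two of their ideas reappear here: one node can act as a proxy for a whole cluster, and different sources should use different proxies. Their clusters are chosen for low diameter, which keeps routes short but does not give the proxy any bandwidth. For weighted graphs they simulate an existing algorithm round by round, with a slowdown of about $n$. Our pieces are chosen for high conductance, and we design the shortest-path algorithm so that it needs no round-by-round simulation.

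The closest technique, besides that of~\cite{DDP12}, is the random filtered broadcast of Bernstein and Nanongkai~\cite{BN19}. It applies the same kind of pruning, one source at a time, to minimize $d(s,c)+d(c,v)$ over intermediate nodes $c$, and we follow it in this. Its analysis assumes that the exact distances from the intermediate nodes are already known. The surrounding algorithm meets this assumption with the help of hop-limited Bellman--Ford computations, in which a node may update its estimate for a single source polynomially many times. Our Lemma~\ref{lem:bunch} holds for an arbitrary table, which lets us do without Bellman--Ford. Pruning by a random order goes back at least to Cohen's least-element lists~\cite{Coh97}.

The tools from which we assemble the servers are known. Covering the edges by repeated expander decompositions is familiar from distributed triangle listing~\cite{CPSZ21}, and we use the decomposition of Chang and Saranurak~\cite{CS20}. Chang and Su~\cite{CS22} use random walks to gather an expander at one high-degree node in minor-free networks. Routing in expanders along random walks appears in~\cite{BFU94,GKS17}. Scheduling by random delays is due to Leighton, Maggs, and Rao~\cite{LMR94}, and was extended to general distributed algorithms by Ghaffari~\cite{Gha15}.

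\subsection{Model and Notation}\label{sec:model}

The network is a connected simple undirected graph $G=(V,E)$ with $n$ nodes and $m$ edges. A \emph{word} is $O(\log n)$ bits. Every node has a distinct one-word identifier, knows $n$, and has private random bits. All nodes start together. In each round of the CONGEST model~\cite{Pel00}, a node may send a message of $O(1)$ words over each of its edges, or leave the edge silent. Local computation is free. ``With high probability'' means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance.

Each edge $\{u,v\}$ has two weights $w(u,v)$ and $w(v,u)$, known to both endpoints. A weight is either $\infty$ or an integer of absolute value at most polynomial in $n$. If $w(u,v)$ is finite we call $(u,v)$ an \emph{arc}. Weights do not affect communication, which is always possible in both directions. Unless we say otherwise, no directed cycle has negative weight. We write $d(u,v)$ for the least weight of a path of arcs from $u$ to $v$. In APSP, each node $v$ must output $d(s,v)$ for all $s\in V$.

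We break ties by counting hops. The \emph{length} of a walk is the pair (weight, number of arcs), so an arc has length $\ell(u,v)=(w(u,v),1)$. Lengths are added coordinatewise and compared lexicographically, and $\hops(a)$ is the second coordinate of a length $a$. Let $\delta(u,v)$ be the least length of a walk from $u$ to $v$, or $\infty$ if there is none, and call a walk of that length \emph{optimal}. Every cycle has length greater than $(0,0)$, so optimal walks are simple paths. Their subpaths are optimal, $\delta$ satisfies the triangle inequality, and the first coordinate of $\delta(u,v)$ is $d(u,v)$.

A few preliminary steps fit easily within our budget. Neighbors exchange identifiers, using $2m\le n^2$ messages. We then build a rooted spanning tree of $G$ in $O(n\log n)$ rounds and $O(m+n\log n)$ messages~\cite{GHS83}. By pipelining, $O(N)$ words can be made known to all nodes of an $N$-node tree in $O(N)$ rounds and $O(N^2)$ messages. We do this with the identifiers, so we may take $V=\{1,\dots,n\}$. Every step of our algorithm is allotted a number of rounds that depends only on $n$, so all nodes know when the next step begins.

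\section{Distributed Shortest Paths}\label{sec:main}

A \emph{table} $X$ assigns a length or $\infty$ to every ordered pair of nodes. It is stored by columns: node $v$ holds $X(u,v)$ for all $u$. We call $X$ \emph{$r$-accurate} if $X(u,v)\ge\delta(u,v)$ for all pairs, with equality whenever $\delta(u,v)$ is finite and $\hops(\delta(u,v))\le r$. The initial table has $X(v,v)=(0,0)$, $X(u,v)=\ell(u,v)$ on arcs, and $\infty$ elsewhere. It is $1$-accurate, and an $n$-accurate table solves APSP. It is therefore enough to double the accuracy $k=\lceil\log_2 n\rceil$ times.

Throughout this section $E$ is partitioned into subgraphs called \emph{pieces}. The node set $V(H)$ of a piece $H$ consists of the endpoints of its edges, so pieces may share nodes. A \emph{port} is a pair $(H,v)$ with $v\in V(H)$. We choose the pieces in Section~\ref{sec:servers}.

\subsection{Pruned Squaring}\label{sec:squaring}

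We first define one doubling step without regard to communication. Its input is a table $X$ and its output is a table $X'$. For $0\le i\le k$, each node puts itself in the set $A_i$ with probability $2^{-i}$, so that $A_0=V$. All of these choices are independent, and they are made afresh in each doubling step. In particular the sets need not be nested.

Each source $s$ is treated separately, so we fix $s$ and leave it out of the notation. For a node $c$, which we think of as a \emph{center}, and an arc $(u,v)$, define
\[
\offer(c,u,v)=\bigl(X(s,c)+X(c,u)+\ell(u,v),\ -\hops(X(s,c)),\ c\bigr).
\]
The offer is $\infty$ if its first entry is $\infty$. Offers are compared lexicographically. Thus among equally long ways of reaching $v$, we prefer the one whose center is the most hops away from $s$.

We run phases $i=k,k-1,\dots,0$. During phase $i$ each port has a fixed \emph{threshold} $\theta_i(H,v)$, starting with $\theta_k(H,v)=\infty$. The first three definitions below apply to every $c\in V$, whether or not it belongs to $A_i$.
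\begin{itemize}
\item An arc $(u,v)$ of a piece $H$ is \emph{open for $c$} if $\offer(c,u,v)<\theta_i(H,v)$.
\item The \emph{cluster} $C_i(c)$ consists of $c$ and all nodes reachable from $c$ along arcs that are open for $c$.
\item The center $c$ \emph{reaches} the port $(H,v)$ if some arc $(u,v)$ of $H$ with $u\in C_i(c)$ is open for $c$. In that case $\mu_i(c,H,v)$ is the least value of $\offer(c,u,v)$ over such arcs.
\item The \emph{bunch} $B_i(H,v)$ is the set of centers in $A_i$ that reach $(H,v)$.
\end{itemize}
The next threshold $\theta_{i-1}(H,v)$ is the minimum of $\theta_i(H,v)$ and the values $\mu_i(c,H,v)$ for $c\in B_i(H,v)$. After the last phase we set
\[
X'(s,v)=\min\{X(s,c)+X(c,v) \ :\ 0\le i\le k,\ c\in A_i,\ v\in C_i(c)\}.
\]
A finite entry of $X'$ is the sum of two entries of $X$. Over $k$ doubling steps the coordinates therefore grow by a factor of at most $2^k\le 2n$, and entries always fit in $O(1)$ words.

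Pruning may make $X'$ larger than the true min-plus square of $X$. We now show that it does no harm on the pairs that matter.

\begin{lemma}\label{lem:accurate}
If $X$ is $r$-accurate, then $X'$ is $2r$-accurate, for every outcome of the sampling.
\end{lemma}
\begin{proof}
The triangle inequality gives $X'\ge\delta$. Suppose that $\delta(s,t)$ is finite and that $h=\hops(\delta(s,t))\le 2r$. Let
\[
Z=\{c\in V : X(s,c)+\delta(c,t)=\delta(s,t)\}.
\]
The node $c_0$ that lies $\min\{r,h\}$ hops along an optimal path from $s$ to $t$ has $X(s,c_0)=\delta(s,c_0)$, so it belongs to $Z$. Let $c^*$ be the member of $Z$ that minimizes $(-\hops(X(s,c)),c)$. Then $\hops(X(s,c^*))\ge\min\{r,h\}$, and hence $\hops(\delta(c^*,t))\le h-\min\{r,h\}\le r$. Let $c^*=v_0,v_1,\dots,v_p=t$ be an optimal path. Since $p\le r$, we have $X(c^*,v_j)=\delta(c^*,v_j)$ for every $j$.

Fix $j\ge1$. We claim that $\offer(c^*,v_{j-1},v_j)<\offer(c,u,v_j)$ for every $c\ne c^*$ and every arc $(u,v_j)$. The first offer is finite, so we may assume that the second is too. Let $\lambda^*$ and $\lambda$ be their first entries. We have $\lambda^*=X(s,c^*)+\delta(c^*,v_j)$, so $\lambda^*+\delta(v_j,t)=\delta(s,t)$. On the other hand,
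\[
\lambda+\delta(v_j,t)\ \ge\ X(s,c)+\delta(c,t)\ \ge\ \delta(s,t).
\]
Thus $\lambda\ge\lambda^*$. If they are equal then $c\in Z$, and the last two entries of the offers favor $c^*$ by its choice. This proves the claim.

Let $i$ be the earliest phase with $c^*\in A_i$, which exists because $A_0=V$. In that phase every threshold at $v_j$ is either $\infty$ or an offer made to $v_j$ by a center other than $c^*$. By the claim, every arc of the path is open for $c^*$. So $t\in C_i(c^*)$, and $X'(s,t)\le X(s,c^*)+X(c^*,t)=\delta(s,t)$.
\end{proof}

Next we bound the bunches. In~\cite{TZ05,DDP12} a node ranks all centers by their true distance, and its threshold comes from the best sampled center. Here the best sampled center may be stopped at another node and never arrive. We therefore rank only the centers that \emph{would} arrive if they were sampled, and use the fact that this set can only shrink.

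\begin{lemma}\label{lem:bunch}
For any table $X$, source $s$, port $(H,v)$, phase $i$ and integer $x\ge3$, the probability that $|B_i(H,v)|\ge x$ is at most $(2/3)^x$.
\end{lemma}
\begin{proof}
For $i=k$ the bunch is a subset of $A_k$, and $\Pr[|A_k|\ge x]\le\binom nx n^{-x}\le 1/x!\le(2/3)^x$.

Now let $i<k$, and condition on all the sets $A_j$ with $j>i+1$. This determines the thresholds of phase $i+1$ at all ports. It therefore determines which centers $c\in V$ reach $(H,v)$ in phase $i+1$, along with their values $\mu_{i+1}(c,H,v)$. These values are distinct. List the centers in increasing order of value. The list does not depend on $A_{i+1}$ or $A_i$.

Suppose that $c$ reaches $(H,v)$ in phase $i$. Thresholds never increase, so every arc that is open for $c$ in phase $i$ was open for $c$ in phase $i+1$. Hence $C_i(c)\subseteq C_{i+1}(c)$, the center $c$ is on the list, and for every $c'\in A_{i+1}$ on the list,
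\[
\mu_{i+1}(c,H,v)\ \le\ \mu_i(c,H,v)\ <\ \theta_i(H,v)\ \le\ \mu_{i+1}(c',H,v).
\]
So every member of $B_i(H,v)$ precedes every member of $A_{i+1}$ on the list.

Mark the entries of the list that lie in $A_i\cup A_{i+1}$. If $|B_i(H,v)|\ge x$, then there are at least $x$ marked entries and the first $x$ of them lie outside $A_{i+1}$. An entry lies in $A_{i+1}$ with probability $2^{-i-1}$, and is marked with probability at most $3\cdot2^{-i-1}$. Given the set of marked entries, each of them therefore lies in $A_{i+1}$ independently with probability at least $1/3$. The lemma follows.
\end{proof}

By a union bound there is a number $\beta=O(\log n)$ such that, with high probability, every bunch has size at most $\beta$, for all sources, ports, phases and doubling steps.

\subsection{Distributed Algorithm}\label{sec:algorithm}

If clusters were grown by flooding, a node would accept few offers but could receive one from every neighbor. To avoid paying for rejected offers, we make the comparisons at a node that knows the whole piece.

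\begin{definition}\label{def:servers}
A \emph{$(\nu,L,\kappa)$-server system} consists of the following.
\begin{enumerate}
\item A partition of $E$ into pieces with one-word names, such that each node lies in at most $\nu$ pieces and knows which they are.
\item For every source $s$ and piece $H$, a \emph{server} $\sigma(s,H)\in V(H)$ that knows its role and knows all edges of $H$ with their weights.
\item For every source $s$ and port $(H,v)$, a \emph{channel}, which is a walk in $G$ of at most $L$ edges between $\sigma(s,H)$ and $v$. Given $(s,H,v)$ and a position on this walk, the node at that position knows the previous and the next node.
\end{enumerate}
All the channels together may traverse each edge at most $\kappa n$ times.
\end{definition}

For the moment we assume that such a system is given. We construct one with polylogarithmic parameters in Section~\ref{sec:servers}. A \emph{note} is a packet of $O(1)$ words sent along a channel in either direction. It carries the name of the channel and its current position, so it costs one message per edge traversed.

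Phase $i$ for source $s$ is carried out by Algorithms~\ref{alg:node} and~\ref{alg:server}. At the start of a doubling step, each node $v$ sets $X'(s,v)=\infty$ and each server sets its thresholds to $\infty$. The table $X$ is left unchanged until the step ends, and is then replaced by $X'$.

\begin{algorithm}[ht]
\caption{Node $v$ in phase $i$, for source $s$}\label{alg:node}
\DontPrintSemicolon
\SetKwProg{Proc}{Procedure}{:}{}
\SetKwProg{When}{When}{:}{}
\When{the phase starts}{
  \lIf{$v\in A_i$}{\textsc{Join}$(v,X(s,v))$}
}
\When{a note $\textsc{invite}\langle c,a\rangle$ arrives}{
  \lIf{$v$ has not joined $c$ in this phase}{\textsc{Join}$(c,a)$}
}
\Proc{\textsc{Join}$(c,a)$}{
  Record that $v$ has joined $c$\;
  $X'(s,v)\leftarrow\min\{X'(s,v),\,a+X(c,v)\}$\;
  \lForEach{piece $H$ containing $v$}{send $\textsc{report}\langle c,a,X(c,v)\rangle$ to $\sigma(s,H)$}
}
\end{algorithm}

\begin{algorithm}[ht]
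\caption{Server $\sigma(s,H)$ in phase $i$}\label{alg:server}
\DontPrintSemicolon
\SetKwProg{When}{When}{:}{}
\When{the phase starts}{
  \lForEach{$v\in V(H)$}{$\theta_{i-1}(H,v)\leftarrow\theta_i(H,v)$}
}
\When{a note $\textsc{report}\langle c,a,b\rangle$ arrives from $u$, and $a+b\ne\infty$}{
  \ForEach{arc $(u,v)$ of $H$}{
    $o\leftarrow(a+b+\ell(u,v),\,-\hops(a),\,c)$\;
    \If{$o<\theta_i(H,v)$}{
      $\theta_{i-1}(H,v)\leftarrow\min\{\theta_{i-1}(H,v),\,o\}$\;
      \lIf{this server has not invited $v$ to $c$ in this phase}{send $\textsc{invite}\langle c,a\rangle$ to $v$}
    }
  }
}
\end{algorithm}

\begin{lemma}\label{lem:protocol}
Suppose that the servers start phase $i$ with the thresholds $\theta_i$, and that all notes are delivered, in any order. Then the nodes that join a center $c\in A_i$ are exactly those of $C_i(c)$, and the servers end with the thresholds $\theta_{i-1}$ of Section~\ref{sec:squaring}. If all bunches have size at most $\beta$, then each channel carries at most $\gamma=1+(\nu+1)\beta$ notes.
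\end{lemma}
\begin{proof}
Every note about a center $c$ has $c\in A_i$ and $a=X(s,c)$. A report from $u$ also has $b=X(c,u)$. Thus the value $o$ computed by the server is $\offer(c,u,v)$, and its test succeeds exactly when $(u,v)$ is open for $c$. By induction on the sequence of deliveries, only nodes of $C_i(c)$ join $c$. By induction along a path of open arcs, all of them do.

The offers of $c$ that pass the test at $(H,v)$ are therefore those on the open arcs $(u,v)$ of $H$ with $u\in C_i(c)$. This gives the correct new threshold, and shows that the channel of $(H,v)$ carries one invitation for each member of $B_i(H,v)$ and no others. Node $v$ has at most $\nu$ ports, so it joins at most $1+\nu\beta$ centers, counting itself. It sends one report on the channel for each of them.
\end{proof}

We must run these protocols for all $n$ sources together. We use the standard method of random delays, and include the proof in order to account for messages.

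\begin{lemma}[\cite{LMR94,Gha15}]\label{lem:delays}
Let $P_1,\dots,P_n$ be deterministic protocols that do not modify each other's data. Suppose that each ends within $T$ rounds when run alone, and that these runs together send at most $C$ messages over each edge, where $T$ and $C$ are polynomial in $n$ and known to all nodes. Then with high probability all of the protocols can be completed in $O((T+C)\log n+n)$ rounds, with $O(n^2)$ messages in addition to their own.
\end{lemma}
\begin{proof}
The root of the spanning tree draws independent uniform delays $\Delta_1,\dots,\Delta_n\in\{1,\dots,C\}$ and broadcasts them. Time is then divided into $T+C$ slots of $x=\Theta(\log n)$ rounds. Round $j$ of $P_s$ is performed in slot $j+\Delta_s$, and its messages are tagged with $s$.

Fix a slot, an edge and a direction. If $P_s$ sends $C_s$ messages over this edge in total, then it needs the edge in this slot with probability at most $C_s/C$, and then for only one message. These events are independent and their probabilities sum to at most $1$. So the probability that $x$ of them occur is at most $1/x!$. A union bound shows that, with high probability, no slot overflows.
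\end{proof}

\begin{lemma}\label{lem:phase}
If all bunches have size at most $\beta$, then with high probability one phase can be completed for all sources in $O((\nu L+\kappa)\nu n\log^2n)$ rounds and $O(\nu^2Ln^2\log n)$ messages.
\end{lemma}
\begin{proof}
Fix the server system, the table and the sets $A_i$. Let $P_s$ be the protocol that runs the phase for source $s$ as follows. Notes wait in a first-in first-out queue at each end of each edge, with ties broken by a fixed rule, and every nonempty queue sends one note per round. This protocol is deterministic.

There are at most $\nu n$ ports, so by Lemma~\ref{lem:protocol} the protocol $P_s$ sends at most $T=\nu nL\gamma$ messages. After the start of the phase, new notes are created only in response to arriving notes. Hence, when $P_s$ runs alone, at least one message is sent in every round until it is over, and it ends within $T$ rounds. This bound includes all the time that notes spend waiting near a busy server.

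By Definition~\ref{def:servers}, the $n$ protocols together send at most $C=\kappa n\gamma$ messages over any edge. We now apply Lemma~\ref{lem:delays}, with $\gamma=O(\nu\log n)$. The number of messages is at most $nT+O(n^2)$.
\end{proof}

There are $k$ doubling steps of $k+1$ phases each. Lemmas~\ref{lem:accurate}, \ref{lem:bunch}, \ref{lem:protocol} and~\ref{lem:phase} therefore give the following.

\begin{theorem}\label{thm:given}
Given a server system in which $\nu$, $L$ and $\kappa$ are at most $\polylog n$, APSP can be solved with high probability in $\Ot(n)$ rounds and $\Ot(n^2)$ messages.
\end{theorem}

\subsection{Building the Servers}\label{sec:servers}

It remains to construct the server system. Consider a regular piece with $N$ nodes and degree $D$. Its $nN$ channels end at servers, and an edge may be used only $\Ot(n)$ times, so we want about $N/D$ servers. Teaching the piece to one server takes about $ND$ messages. The product is $N^2$ whatever the value of $D$, which is within our budget. To realize this calculation we need pieces without bottlenecks.

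The \emph{conductance} of a graph is the minimum, over all partitions of its nodes into two nonempty sides, of the number of crossing edges divided by the smaller of the two sides' total degrees. We use the randomized expander decomposition of Chang and Saranurak, with the fraction of leftover edges set to one half.

\begin{theorem}[\cite{CS20}]\label{thm:CS}
There are a value $\phi=1/\polylog n$ and a randomized CONGEST algorithm with the following property. Run on a graph $(V,F)$ with $n$ nodes, it takes $\polylog n$ rounds and with high probability finds node-disjoint subgraphs, each of conductance at least $\phi$, that together contain at least half of the edges of $F$. Each node learns which of its edges lie in these subgraphs.
\end{theorem}

\begin{lemma}\label{lem:pieces}
With high probability, in $\polylog n$ rounds and $\Ot(m)$ messages we can partition $E$ into pieces of conductance at least $\phi$, such that each node lies in at most $\nu=2k$ pieces.
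\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:CS} to the edges not yet placed in a piece, make each resulting subgraph that has an edge into a piece, and repeat. Since $m<2^{2k}$, no edges remain after $2k$ iterations. A node gains at most one piece per iteration, and each round uses at most $2m$ messages.
\end{proof}

From now on each piece communicates over its own edges only, so all pieces can work at the same time. Fix a piece $H$ with $N$ nodes and $M$ edges, and let $\deg$ denote degree in $H$. Note that $N/2\le M\le N^2/2$.

The \emph{lazy walk} on $H$ stays in place with probability $1/2$, and otherwise moves to a uniformly random neighbor in $H$. It ignores the weights. Let $Q$ be its transition matrix and let $\pi(v)=\deg(v)/(2M)$. By the mixing bound of Sinclair and Jerrum~\cite{SJ89}, we have $|Q^t(u,v)/\pi(v)-1|\le 2M(1-\phi^2/8)^t$ for all $u$, $v$ and $t$. Taking $\tau=\lceil8\phi^{-2}\ln(2n^2)\rceil=\polylog n$ gives
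\begin{equation}\label{eq:mix}
\tfrac12\pi(v)\ \le\ Q^\tau(u,v)\ \le\ \tfrac32\pi(v)\qquad\text{for all }u,v\in V(H).
\end{equation}
In particular, any two nodes of $H$ are within $\tau$ hops of each other in $H$. Flooding the smallest identifier for $O(\tau)$ rounds thus gives $H$ a leader and a spanning tree, with $O(\tau M)$ messages. We name $H$ by its leader and its iteration in Lemma~\ref{lem:pieces}. Using the tree, all nodes of $H$ learn the identifiers and degrees of all nodes of $H$, in $O(N)$ rounds and $O(N^2)$ messages.

\begin{lemma}\label{lem:assign}
Without further communication, the nodes of $H$ can agree on servers $\sigma(s,H)$ for all $s\in V$ such that
\begin{enumerate}
\item every server has degree at least $M/N$,
\item a server $z$ is assigned at most $3n\deg(z)/N$ sources, and
\item there are at most $N^2/M$ distinct servers.
\end{enumerate}
\end{lemma}
\begin{proof}
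Call $z$ \emph{heavy} if $\deg(z)\ge M/N$, and give it a quota of $\lceil2n/N\rceil\deg(z)\le3n\deg(z)/N$ sources. The other nodes have total degree less than $M$. So the heavy nodes have total degree at least $M\ge N/2$, and their quotas sum to at least $n$. Go through the heavy nodes in order of identifier and hand out the sources $1,\dots,n$, filling each quota before starting the next. Every quota is at least $2nM/N^2$, so at most $N^2/(2M)+1\le N^2/M$ nodes are used.
\end{proof}

The next observation controls congestion in both of the remaining steps.

\begin{lemma}\label{lem:load}
Suppose that at most $\alpha\deg(u)$ lazy walks start at each node $u$ of $H$. Then in any one step, the expected number that cross a given edge in a given direction is at most $\alpha/2$.
\end{lemma}
\begin{proof}
The vector of degrees is stationary for $Q$, and $Q$ has nonnegative entries. By induction, the expected number of walks at $u$ is at most $\alpha\deg(u)$ at all times. Each of them leaves along a given edge with probability $1/(2\deg(u))$.
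\end{proof}

\begin{lemma}\label{lem:learn}
With high probability, all servers of $H$ can learn all edges of $H$ and their weights in $O(\tau n\log n)$ rounds and $O(\tau N^2\log n)$ messages.
\end{lemma}
\begin{proof}
Let $g\ge 8$ be an integer that is a sufficiently large multiple of $\log n$. Each server creates $gM$ tokens, labeled with its identifier and a serial number. Every token takes an independent lazy walk of $\tau$ steps. By part 1 of Lemma~\ref{lem:assign}, we have $gM\le gn\deg(z)$ for every server $z$. So by Lemma~\ref{lem:load} and a Chernoff bound, more than $gn$ tokens cross a given edge in a given direction and step with probability at most $e^{-gn/6}$. We allot $gn$ rounds to each step, which is enough with high probability.

By~\eqref{eq:mix}, the expected number of tokens of $z$ that end at $v$ is at least $gM\pi(v)/2=g\deg(v)/4$. By another Chernoff bound, fewer than $g\deg(v)/8$ do so with probability at most $e^{-g/32}$. With high probability, then, every node $v$ holds at least $\deg(v)$ tokens of every server. For each server, $v$ writes each of its edges in $H$, with both weights, on a different token of that server. The tokens return home by running the recorded schedule backwards.

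By part 3 of Lemma~\ref{lem:assign} there are at most $gN^2$ tokens, and each costs at most $2\tau$ messages.
\end{proof}

A server that knows $H$ can choose its channels by itself, simulating random walks in its own memory.

\begin{lemma}\label{lem:channels}
With high probability, in $O(\tau^2n)$ rounds and $O(\tau^2nN)$ messages we can set up channels inside $H$ for all sources and all ports of $H$, such that each has at most $2\tau$ edges and together they traverse each edge at most $36\tau n$ times.
\end{lemma}
\begin{proof}
Independently for every source $s$ and node $v\in V(H)$, the server $z=\sigma(s,H)$ samples two walks of $\tau$ steps. The first, $W_1$, is a lazy walk from $v$. The second, $W_2$, is a lazy walk from $z$ conditioned to end where $W_1$ ends. The channel is $W_2$ followed by the reverse of $W_1$.

Exactly $n\le n\deg(v)$ of the walks $W_1$ start at each node $v$. By Lemma~\ref{lem:load}, at most $n/2$ of them are expected to cross a given edge in a given direction and step.

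For the walks $W_2$, let $\omega$ be a trajectory of $\tau$ steps from $z$ to some node $y$, and let $p(\omega)$ be its probability under the unconditioned lazy walk. By~\eqref{eq:mix},
\[
\Pr[W_2=\omega]\ =\ Q^\tau(v,y)\cdot\frac{p(\omega)}{Q^\tau(z,y)}\ \le\ 3p(\omega).
\]
By part 2 of Lemma~\ref{lem:assign}, at most $3n\deg(z)$ of these walks start at $z$. If they were unconditioned, Lemma~\ref{lem:load} would bound the expected number of crossings by $3n/2$. So the true expectation is at most $9n/2$.

Different channels are independent. By a Chernoff bound and a union bound, with high probability at most $9n$ channels cross any edge in any one direction in any one of the $2\tau$ steps. Summing over steps and directions gives $36\tau n$.

To set up a channel, $z$ sends along it a packet of $O(\tau)$ words that lists $(s,H,v)$ and the whole walk. All packets take their $j$th step together, which needs $O(\tau n)$ rounds for each $j$. There are $nN$ packets, and each costs $O(\tau^2)$ messages. The nodes record the walk with its stationary steps deleted.
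\end{proof}

The numbers of nodes in the pieces sum to at most $\nu n$, and each is at most $n$. Hence the quantities $M$, $N^2$ and $nN$ each sum to at most $\nu n^2$ over all pieces. Lemmas~\ref{lem:pieces}, \ref{lem:assign}, \ref{lem:learn} and~\ref{lem:channels} thus construct, with high probability, a $(2k,2\tau,36\tau)$-server system in $\Ot(n)$ rounds and $\Ot(n^2)$ messages. Combining this with Theorem~\ref{thm:given}, we obtain Theorem~\ref{thm:intro_main}.

\begin{theorem}\label{thm:main}
In any network with directed weights and no negative cycle, exact APSP can be solved with high probability in $\Ot(n)$ rounds and $\Ot(n^2)$ messages.
\end{theorem}

\section{Extensions and Optimality}\label{sec:ext}

\subsection{Paths and Cycles}

Once distances are known, paths and cycles are usually found by having neighbors compare their distance vectors. That would cost $\Theta(mn)$ messages, so we let the servers make the comparisons.

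\begin{lemma}\label{lem:exchange}
Suppose that each node $v$ holds $O(1)$ words $y(s,v)$ for every source $s$. With high probability, in $\Ot(n)$ rounds and $\Ot(n^2)$ messages, every server $\sigma(s,H)$ can learn $y(s,v)$ for all $v\in V(H)$ and then send a reply of $O(1)$ words to each of these nodes.
\end{lemma}
\begin{proof}
Each channel carries one note in each direction. The proof of Lemma~\ref{lem:phase} applies with $\gamma=2$.
\end{proof}

\begin{corollary}\label{cor:ext}
With high probability, in $\Ot(n)$ rounds and $\Ot(n^2)$ messages we can decide whether there is a negative cycle. If there is none, then within the same bounds we can compute loop-free shortest-path routing tables, the diameter, the radius, and the minimum weight of a directed cycle. For symmetric nonnegative weights we can also compute the minimum weight of an undirected cycle.
\end{corollary}
\begin{proof}
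Only Lemma~\ref{lem:accurate} used the absence of negative cycles, so the algorithm keeps its cost bounds on every input. Let $X$ be its final table, and let $x(s,v)$ be the weight coordinate of $X(s,v)$, possibly $\infty$. The entry $x(s,s)$ is finite, because $s$ joins its own cluster in phase $0$ of every step. Using Lemma~\ref{lem:exchange}, the servers test whether $x(s,v)\le x(s,u)+w(u,v)$ for all sources $s$ and arcs $(u,v)$, and the outcomes are combined over the spanning tree. If there is no negative cycle, then $x=d$ and every test passes. Conversely, suppose that every test passes and that $s$ lies on a cycle. Then $x(s,\cdot)$ is finite all around the cycle, and adding up the inequalities shows that its weight is nonnegative.

Now assume that there is no negative cycle. By Lemma~\ref{lem:exchange}, each node $v\ne s$ that is reachable from $s$ can learn a \emph{parent} $u$ with $\delta(s,u)+\ell(u,v)=\delta(s,v)$, since at least one of its pieces contains such an arc. The hop count drops by one from a node to its parent, so the parents form a shortest-path tree. If we repeat the computation with all arcs reversed, then $v$ learns $d(v,s)$, and its parent is its next hop towards $s$. This gives the routing tables.

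The diameter and the radius are the maximum and the minimum over $v$ of $\max_sd(v,s)$. The minimum weight of a directed cycle is the minimum of $w(u,v)+d(v,u)$ over all arcs. Each of these terms is known to some node, so one aggregation over the spanning tree suffices.

For undirected cycles, each node sends its distance and its parent to its servers. They minimize $d(s,u)+w(u,v)+d(s,v)$ over all sources $s$ and all edges $\{u,v\}$ outside the tree of $s$. Each finite value is at least the weight of the cycle that the edge closes in that tree. If $s$ lies on a minimum cycle, then some edge of this cycle is outside the tree of $s$, and its value is at most the weight of the cycle. So the overall minimum is correct.
\end{proof}

\subsection{Asynchronous Networks}

In an asynchronous network there are no rounds. Each message arrives after an arbitrary finite delay, and time is measured in units of the longest delay. We use Awerbuch's synchronizer $\gamma$ with its parameter set to $2$~\cite{Awe85}. After an initialization that takes $O(n\log n)$ time and $O(n^2)$ messages, it reproduces any synchronous execution of $R$ rounds and $Y$ messages in $O(R\log n)$ time and with $O(Y+nR)$ messages.

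The term $nR$ would be cubic for an algorithm that takes $n^2$ rounds. For ours $R=\Ot(n)$, so the overhead stays within $\Ot(n^2)$. Applying the synchronizer to Theorem~\ref{thm:main} and Corollary~\ref{cor:ext} completes the proof of Theorem~\ref{thm:intro_ext}.

\subsection{A Lower Bound for Every Network}\label{sec:lower}

Finally we prove Theorem~\ref{thm:intro_lower}. The limit on rounds is needed because the time at which a message is sent can itself carry information.

\begin{theorem}
Let $G$ be any connected $n$-node network, known to all nodes. Suppose that for every choice of symmetric weights in $\{1,\dots,n^2\}$, with probability at least $2/3$ an algorithm solves APSP on $G$ within $n^{O(1)}$ rounds and $Y$ messages. Then $Y=\Omega(n^2)$.
\end{theorem}
\begin{proof}
Fix a spanning tree of $G$. Give every edge outside the tree weight $n^2$, and consider all $n^{n-1}$ ways of giving the tree edges weights in $\{1,\dots,n\}$. All shortest paths lie in the tree, so a tree edge $\{u,u'\}$ has weight $|d(u,v)-d(u',v)|$ for every node $v$. The correct output of any single node therefore determines the whole input.

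By averaging, we can fix the random bits so that the algorithm succeeds within its bounds on at least $\frac23n^{n-1}$ of these inputs. At least $n/2$ nodes have degree at most $3$ in the tree. On each successful input, one of these nodes, say $v$, receives at most $q=\lfloor2Y/n\rfloor$ messages.

The output of $v$, and hence the input, is determined by the identity of $v$, the weights of its tree edges, and the round, sender and content of each message it receives. For some constant $a$ there are fewer than $n^a$ possible triples of round, sender and content, so there are at most $n^{aq}$ lists of at most $q$ triples. It follows that $\frac23n^{n-1}\le n\cdot n^3\cdot n^{aq}$. Hence $aq\ge n-6$, and $Y\ge n(n-6)/(2a)$.
\end{proof}

\section{Conclusions}

We have shown that exact APSP is singularly optimal in the CONGEST model: $\Ot(n)$ rounds and $\Ot(n^2)$ messages can be achieved together, for directed graphs with positive and negative weights. The pruning rule that was developed for distance sketches reduces the work for one source to a near-linear number of notes, whatever their timing, and servers placed in expanders deliver these notes without overloading any edge.

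Some questions remain. Our polylogarithmic factors are large, since they include the mixing time guaranteed by the expander decomposition, and we have not tried to optimize them. A server stores an entire piece, which may take $\Theta(m)$ words, and it would be interesting to reach the same bounds with $\Ot(n)$ words per node. We also use randomness for the pieces, the channels, the pruning and the schedule, and we do not know whether a deterministic algorithm can meet both bounds at once.

\end{document}
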